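\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asmp}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
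\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Lyapunov functions and mixing in chains of rotators]{Strict Lyapunov functions and mixing in chains of rotators of arbitrary length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a chain of $N$ rotators with analytic non-degenerate interaction, in which one or both end rotators are coupled to Langevin thermostats of arbitrary non-negative temperatures. For every $N$ we construct a strict Lyapunov function for the generator. It extends to the stochastic chain the energy dissipation rate found by Dymov, Lokutsievskiy and Sarychev in the absence of noise, and we prove that the exponent in this rate is optimal. At positive temperatures we deduce that the chain has a unique stationary measure and mixes at a stretched exponential rate, again with the optimal exponent. Previously mixing was known for $N\le4$. The construction combines averaging along periodic directions with Dirichlet's approximation theorem.
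\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}

A chain of $N\ge2$ rotators is the system on $\cM=\R^N\times\T^N$, $\T=\R/2\pi\Z$, with the Hamiltonian
\begin{equation}\label{H}
H(p,q)=\frac{|p|^2}{2}+\sum_{j=1}^{N-1}V_j(r_j),\qquad r_j:=q_j-q_{j+1}.
\end{equation}
Adding constants to the potentials, we arrange that $H\ge1$. We attach Langevin thermostats to the sites of a set $\cB$, which is either $\{1\}$ or $\{1,N\}$:
\begin{equation}\label{eq}
\dot q_j=p_j,\qquad \dot p_j=-\p_{q_j}H+\mathbf 1_{j\in\cB}\big(-\ga_jp_j+\sqrt{2\ga_jT_j}\,\dot B_j\big).
\end{equation}
Here $\ga_b>0$ and $T_b\ge0$ for $b\in\cB$, and $B_b$ are independent standard Brownian motions. With the Poisson bracket $\{f,g\}=\p_qf\cdot\p_pg-\p_pf\cdot\p_qg$, the generator of \eqref{eq} is
\begin{equation}\label{gen}
\cL f=\{f,H\}+\sum_{b\in\cB}\ga_b\big(-p_b\p_{p_b}f+T_b\p^2_{p_b}f\big).
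\end{equation}
All rates below are governed by the largest distance $d$ from a site to $\cB$:
\[
d=N-1\quad\text{if }\cB=\{1\},\qquad d=\lceil N/2\rceil-1\quad\text{if }\cB=\{1,N\}.
\]
We assume $d\ge1$, which excludes only two rotators with two thermostats.

For the damped chain without noise ($\cB=\{1\}$, $T_1=0$), and for $C^3$ potentials such that $V_j'$ and $V_j''$ have no common zero, Dymov, Lokutsievskiy and Sarychev \cite[Theorem 3.1]{DLS} found a function $\wt W$ satisfying
\begin{equation}\label{DLS}
cH^{2d+1}\le\wt W\le CH^{2d+1},\qquad \cL\wt W\le-H+C.
\end{equation}
It shows that a large energy is dissipated at a rate at least $cH^{-(2d-1)}$. They point out that their function stops being a Lyapunov function as soon as $T_1>0$, and raise the problem of finding one that tolerates the noise.

We solve this problem for analytic potentials with the same non-degeneracy, for instance for $V_j=-\cos$ up to a constant. Our main result is Theorem~\ref{t:main}. For any $N$, any temperatures and any $\beta>0$ with $\beta T_b<1$, it provides a smooth function $W=e^{\beta H(1+o(1))}$ such that
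\begin{equation}\label{intro_W}
\cL W\le-c\,H^{-(2d-1)}\,W+C.
\end{equation}
Corollary~\ref{c:poly} then gives \eqref{DLS} at all temperatures. When the temperatures are positive, we show in Theorem~\ref{t:mix} that \eqref{eq} has a unique stationary measure, which attracts all solutions at the rate
\begin{equation}\label{intro_rate}
\exp\big(-c\,t^{1/(2d)}\big).
\end{equation}
Theorem~\ref{t:opt} implies that the exponents in \eqref{DLS} and \eqref{intro_rate} cannot be improved. For the noiseless chain, optimality of the dissipation rate had been observed numerically by Cuneo, Eckmann and Wayne \cite{CEW}. The price of the extension is regularity: potentials of class $C^3$, allowed in \cite{DLS}, are not covered here.

The main obstacle in a long chain is the presence of resonances between several fast rotators. We handle all of them at once by Lochak's method of simultaneous approximation \cite{Lo}. Every large momentum $p$ is close to a vector $\Om$ that generates a periodic flow on $\T^N$. In a ball of some radius $\rho_\Om$ around $\Om$ it suffices to average over a single phase. This yields a small correction of the linear function $\Om\cdot p$, which the thermostats drive downwards. Its exponential is a local Lyapunov function, and we normalize it to be of size
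\[
e^{\beta H}\exp\Big(\frac\beta2\big(\rho_\Om^2-|p-\Om|^2\big)\Big).
\]
This is much larger than $e^{\beta H}$ well inside the ball and much smaller than $e^{\beta H}$ well outside it. We can therefore cut these functions off at negligible cost and take for $W$ their sum over all $\Om$, plus $e^{\beta H}$.

Several ingredients have earlier sources. For a single fast rotator, \cite{CEW} used a normal form to show that the oscillations lose two powers of the frequency at each site and that their square at the damped site gives the dissipation; Proposition~\ref{p:J} extends this to arbitrary periodic directions and to the presence of noise. Removing oscillating terms from a generator by correctors, and adding exponentials of the corrected quantities to $e^{\beta H}$, are techniques of \cite{HM,CEP,CE}. Favouring the more resonant directions by a larger weight is reminiscent of Graf's construction in scattering theory \cite{Gr}.

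\subsection{Motivation: mixing in long chains}

A chain between two thermostats of different temperatures is a basic model of heat conduction. Its stationary measure is not explicit, and even its existence requires a proof. For oscillators whose interaction is at least as strong as the pinning, existence and exponential mixing are known for all lengths; see \cite{EPRB,RBT,CEHRB} and the review \cite{GLM}. Rotators are harder, because a fast rotator almost decouples from its neighbours.

Cuneo, Eckmann and Poquet \cite{CEP} proved mixing for $N=3$, and Cuneo and Eckmann \cite{CE} for $N=4$, both at the rate $\exp(-ct^{1/2})$. Cuneo and Poquet \cite{CP} showed that the exponent $1/2$ is optimal for two rotators and one thermostat. A stretched exponential rate with an exponent depending on the length was conjectured in \cite{CE} for longer chains. To our knowledge, the existence of a stationary measure for $N\ge5$ and $T_1\ne T_N$ has remained open, even for the cosine potential. Theorem~\ref{t:mix} settles these questions for analytic non-degenerate potentials, with the exponent $1/(2\lceil N/2\rceil-2)$. For $N=3,4$ the papers \cite{CEP,CE} treat wider classes of potentials than we do.

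\subsection{Organization of the text}
Section~\ref{s:av} contains the averaging construction, which needs only smoothness of the potentials. In Section~\ref{s:LF} we define $W$ and prove the main theorem. Section~\ref{s:opt} is devoted to optimality and Section~\ref{s:mix} to mixing. Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on $N$, on the potentials and on the fixed parameters, but never on the point of $\cM$ or on the vector $\Om$. The same applies to constants implicit in $O(\cdot)$. Sums over $b$ run over $\cB$.

\section{Averaging along periodic directions}\label{s:av}

\subsection{Almost conserved momenta}
In this section the $V_j$ are arbitrary $C^\infty$ functions. We fix $0<\de\le\de_0:=1/(10N^2)$ and put $\kappa=3N\de$, so that
\begin{equation}\label{kappa}
2N\kappa+\de\le1.
\end{equation}
We also fix a large number $\om_*$.

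\begin{defn}
A vector $\Om=\om v$ is \emph{admissible} if
\[
\om\in\N,\quad \om\ge\om_*,\qquad v\in\Z^N\setminus\{0\},\quad |v|\le\om^\kappa,\quad v_b=0\ \text{ for }b\in\cB.
\]
Different pairs $(\om,v)$ are counted as different vectors. We write
\[
\rho=\om^{1-\de},\qquad\eps=\rho/\om=\om^{-\de},\qquad \cD_s=\{(p,q):|p-\Om|\le s\rho\}.
\]
\end{defn}

Let $a=a_1\ge1$ be the number of zeros with which $\Om$ begins, and let $\nu=\Om_{a+1}$ be its first non-zero component. Then $\om\le|\nu|\le\om^{1+\kappa}$. Define functions $\Psi_m$ on $\T$ with zero mean by $\Psi_0=V_a''$ and $\Psi_m''=\Psi_{m-1}$, and set
\begin{equation}\label{G}
\si_1=\nu^{1-2a},\qquad G_1(q)=\Psi_a(r_a)\prod_{j=1}^{a-1}V_j''(r_j).
\end{equation}
If $N\in\cB$, we define $a_N,\si_N,G_N$ in the same way after renumbering the chain from right to left, which replaces $V_j(r)$ by $V_{N-j}(-r)$. Only finitely many different functions $G_b$ occur. Put $\si=\max_b|\si_b|$. By \eqref{kappa}, and since $a_b\le d$ for at least one $b$,
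\begin{equation}\label{sigma}
\om^{2-2N}\le|\si_b|\le\om^{-1},\qquad \si\ge|\Om|^{1-2d}.
\end{equation}

\begin{prop}\label{p:J}
If $\om_*$ is large enough, then for every admissible $\Om$ there is a smooth function $J_\Om$ on $\cD_3$ such that
\begin{align}
J_\Om&=\Om\cdot p+O(1),\label{J1}\\
\p_{p_b}J_\Om&=\si_bG_b+O(\eps\si),\qquad b\in\cB,\label{J2}\\
\cL J_\Om&=-\sum_b\ga_b\si_b^2G_b^2+O(\eps\si^2).\label{J3}
\end{align}
The implicit constants do not depend on $\om_*$.
\end{prop}

\subsection{The averaging operator}
Let $f$ be a smooth function depending on $\Om$, defined on $\cD_4$ or on a larger domain specified below. We write $f=\cO(A)$, where $A=A(\Om)>0$, if for all multi-indices $\alpha,\alpha'$
\[
|\p_q^\alpha\p_p^{\alpha'}f|\le C_{\alpha\alpha'}\,A\,\rho^{-|\alpha'|}
\]
uniformly in $\Om$. For example, $p-\Om=\cO(\rho)$ and $V_j(r_j)=\cO(1)$. If $f=\cO(A)$ and $g=\cO(A')$, then
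\begin{equation}\label{rules}
fg=\cO(AA'),\qquad\{f,g\}=\cO(AA'/\rho).
\end{equation}
Denote $\p_\Om=\Om\cdot\p_q$ and
\[
\av f=\frac1{2\pi}\int_0^{2\pi}f(p,q+sv)\,ds,\qquad
\p_\Om^{-1}f=\frac1{2\pi\om}\int_0^{2\pi}(s-\pi)f(p,q+sv)\,ds.
\]
The function $g=\p_\Om^{-1}f$ is the unique solution of $\p_\Om g=f-\av f$ with $\av g=0$. If $f=\cO(A)$, then $\av f=\cO(A)$, $\p_\Om^{-1}f=\cO(A/\om)$ and $\p_\Om f=\cO(|\Om|A)$, where $|\Om|\le\om^2$.

We call a linear differential operator $S$ \emph{slow} if it commutes with the shifts $q\mapsto q+sv$ and maps $\cO(A)$ to $\cO(\rho A)$ for every $A$.

\begin{lem}\label{l:inv}
Let $S$ be slow, $\av f=0$ and $\om^{-C}\le A\le\om^C$.

i) If $f=\cO(A)$, then for every fixed $n\ge1$ the function
\[
g=\sum_{i=0}^{n-1}(-\p_\Om^{-1}S)^i\,\p_\Om^{-1}f
\]
satisfies $\av g=0$, $g=\cO(A/\om)$ and $(\p_\Om+S)g=f+\cO(\eps^nA)$.

ii) If $f=\cO(\om^C)$ and $(\p_\Om+S)f=\cO(A)$, then $f=\cO(A/\om)$.
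\end{lem}

\begin{proof}
The operator $\p_\Om^{-1}S$ maps $\cO(A)$ to $\cO(\eps A)$, and $S$ preserves functions with zero average. In i) the sum telescopes: $(\p_\Om+S)g-f$ equals $S$ applied to the last term. For ii) we iterate the identity $f=\p_\Om^{-1}(\p_\Om+S)f-\p_\Om^{-1}Sf$. After $n$ steps it gives $f=\cO(A/\om+\eps^n\om^C)$, and we take $n$ large.
\end{proof}

\subsection{Proof of Proposition \ref{p:J}}
Put $\ell=\Om\cdot p$ and $M=5N$. Note that $\{f,\ell\}=\p_\Om f$ and that $|p|^2/2=\ell+|p-\Om|^2/2-|\Om|^2/2$.

\smallskip
\noindent{\it Step 1: normal form.}
Let $\chi=\cO(A')$ with $A'\le1/\om$. In the variables $((p-\Om)/\rho,q)$ the Hamiltonian vector field of $\chi$ and each of its derivatives are $O(A'/\rho)$. Hence for $|t|\le1$ its flow $\Phi^t$ moves $p$ by $\cO(A')$ and $q$ by $\cO(A'/\rho)$, and
\begin{equation}\label{comp}
f\circ\Phi^t-f=\cO(AA'/\rho)\qquad\text{for }f=\cO(A).
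\end{equation}
Suppose that after $n$ canonical transformations the Hamiltonian has the form $|p|^2/2+Z_n+\cR_n$, with $Z_n=\av{Z_n}=\cO(1)$ and $\cR_n=\cO(\eps^n)$. For $n=0$ this holds on $\cD_5$ with $Z_0=0$. Take $\chi=\p_\Om^{-1}\cR_n=\cO(\eps^n/\om)$. Since $\{\ell,\chi\}=\av{\cR_n}-\cR_n$,
\[
\ell\circ\Phi^1=\ell+\int_0^1(\av{\cR_n}-\cR_n)\circ\Phi^t\,dt=\ell+\av{\cR_n}-\cR_n+\cO(\eps^{n+1}).
\]
By \eqref{comp}, the function $|p-\Om|^2/2+Z_n+\cR_n=\cO(\rho^2)$ changes under $\Phi^1$ by $\cO(\eps^{n+1})$. So the form is reproduced for $n+1$, with $Z_{n+1}=Z_n+\av{\cR_n}$. Each step decreases the radius of the domain by $O(1/\om)$.

After $\lceil M/\de\rceil$ steps we obtain a canonical transformation $\Phi=(P,Q)$, defined on $\cD_4$, whose image contains $\cD_3$. It satisfies
\begin{equation}\label{Phi}
P-p=\cO(1/\om),\qquad X:=Q-q=\cO\big(1/(\rho\om)\big),\qquad\ell\circ\Phi-\ell=\cO(1),
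\end{equation}
and
\[
H\circ\Phi=K+\cR,\qquad K=|p|^2/2+Z,\qquad Z=\av Z=\cO(1),\qquad\cR=\cO(\om^{-M}).
\]
We denote
\[
D=\{\cdot,K\}=\p_\Om+S,\qquad S=(p-\Om)\cdot\p_q+\{\cdot,Z\}.
\]
The operator $S$ is slow, and $D$ commutes with $\p_\Om$.

\smallskip
\noindent{\it Step 2: decay of the oscillations along the chain.}
Since $\Phi$ preserves Poisson brackets, Hamilton's equations give
\begin{equation}\label{DQ}
\begin{split}
DQ_j&=P_j+\cO(\om^{-M}),\\
DP_j&=V'_{j-1}(Q_{j-1}-Q_j)-V_j'(Q_j-Q_{j+1})+\cO(\om^{-M}),
\end{split}
\end{equation}
where $V_0=V_N:=0$. Let $Y_j=\p_\Om Q_j=\Om_j+\p_\Om X_j$. Applying $\p_\Om$ to the resulting equation for $D^2Q_j$, we get
\begin{equation}\label{lin}
D^2Y_j=h_{j-1}(Y_{j-1}-Y_j)+h_j(Y_{j+1}-Y_j)+\cO(\om^{4-M}),
\end{equation}
where $h_j=V_j''(Q_j-Q_{j+1})=V_j''(r_j)+\cO(1/(\rho\om))$. By \eqref{Phi} and \eqref{kappa}, $Y_j=\Om_j+\cO(1)$. Also $\av{Y_j}=\Om_j=0$ for $j\le a$. We claim that for $0\le m\le a$
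\begin{equation}\label{decay}
Y_j=\cO(|\nu|\om^{-2m})\qquad\text{for all }j\le a+1-m.
\end{equation}
This is clear for $m=0$. If it holds for some $m<a$, then for $j\le a-m$ the right-hand side of \eqref{lin} is $\cO(|\nu|\om^{-2m})$. Applying Lemma~\ref{l:inv}.ii to $DY_j$ and then to $Y_j$, we obtain \eqref{decay} for $m+1$.

\smallskip
\noindent{\it Step 3: the leading term.}
Let $\cA$ be the space of functions that do not depend on $q_i$ with $i>a+1$. On $\cA$ we have $\p_\Om=\nu\p_{q_{a+1}}$, and $\av\cdot$ is the average in $q_{a+1}$. Therefore $\p_\Om^{-1}$ preserves $\cA$, and on $\cA$ it maps $\cO(A)$ to $\cO(A/|\nu|)$. The operator $D_0=p\cdot\p_q$ is the sum of $\p_\Om$ and the slow operator $(p-\Om)\cdot\p_q$, which also preserves $\cA$. Hence, given $f\in\cA$ with $\av f=0$ and $f=\cO(A)$, two applications of Lemma~\ref{l:inv}.i with large $n$ produce $g\in\cA$ such that
\[
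\av g=0,\qquad D_0^2g=f+\cO(\om^{-M}),\qquad g=\p_\Om^{-2}f+\cO(\eps A\nu^{-2}).
\]
Put $Y^0_{a+1}=\nu$. For $j=a,\dots,1$ let $Y_j^0$ be the function $g$ corresponding to $f=V_j''(r_j)Y^0_{j+1}$. This $f$ has zero average: for $j=a$ because $V_a''$ has zero mean, and for $j<a$ because $r_j$ is invariant under the shifts and $\av{Y^0_{j+1}}=0$. Writing $m=a+1-j$, we find by induction
\begin{equation}\label{Y0}
Y_j^0=\nu^{1-2m}\Big(\Psi_m(r_a)\prod_{i=j}^{a-1}V_i''(r_i)+\cO(\eps)\Big),\qquad1\le j\le a.
\end{equation}
Next we show that
\begin{equation}\label{YY0}
Y_j-Y_j^0=\cO(|\nu|\om^{-2m-1}),\qquad m=a+1-j=0,\dots,a.
\end{equation}
For $m=0$ this follows from $Y_{a+1}=\nu+\cO(1)$. Let $m\ge1$ and let \eqref{YY0} hold for $m-1$. Then \eqref{lin} and \eqref{decay} imply
\[
D^2Y_j=V_j''(r_j)Y^0_{j+1}+\cO(|\nu|\om^{1-2m}).
\]
The difference $D-D_0=\{\cdot,Z\}$ maps $\cO(A)$ to $\cO(A/\rho)$, while $D$ and $D_0$ map $\cO(A)$ to $\cO(|\Om|A)$. Since $|\Om|/\rho\le\om$, it follows from \eqref{Y0} that $(D^2-D_0^2)Y_j^0=\cO(|\nu|\om^{1-2m})$. Thus $D^2(Y_j-Y_j^0)=\cO(|\nu|\om^{1-2m})$, and two applications of Lemma~\ref{l:inv}.ii give \eqref{YY0}.

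By \eqref{kappa}, $|\nu|\om^{-2a-1}\le|\si_1|\om^{2N\kappa-1}\le\eps|\si_1|$. So \eqref{Y0} and \eqref{YY0} with $j=1$, together with their analogues for the right end if $N\in\cB$, yield
\begin{equation}\label{Yb}
Y_b=\si_bG_b+\cO(\eps\si),\qquad\av{Y_b}=0,\qquad b\in\cB.
\end{equation}
We now split
\[
Q_b=\bar Q_b+\xi_b,\quad\bar Q_b=q_b+\av{X_b},\qquad P_b=\bar P_b+\eta_b,\quad\bar P_b=\av{P_b}.
\]
Because $\Om_b=0$, the function $\bar Q_b$ is invariant under the shifts, and $\bar P_b=\cO(\rho)$. Further, $\xi_b=\p_\Om^{-1}Y_b$, and the first equation in \eqref{DQ} gives $\eta_b=D\xi_b+\cO(\om^{-M})=Y_b+S\xi_b+\cO(\om^{-M})$. Consequently,
\begin{equation}\label{xieta}
\xi_b=\cO(\si/\om),\qquad\eta_b=\si_bG_b+\cO(\eps\si).
\end{equation}

\smallskip
\noindent{\it Step 4: the thermostats.}
Since $\p_{p_b}=\{q_b,\cdot\}$, in the new variables $\p_{p_b}$ becomes $\nabla_b=\{Q_b,\cdot\}$ and the generator becomes
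\[
\wt\cL=D+\{\cdot,\cR\}+\sum_b\ga_b\big(-P_b\nabla_b+T_b\nabla_b^2\big).
\]
We compare it with
\[
\bar\cL=D+\sum_b\ga_b\big(-\bar P_b\bar\nabla_b+T_b\bar\nabla_b^2\big),\qquad\bar\nabla_b=\{\bar Q_b,\cdot\}.
\]
Both $\nabla_b$ and $\bar\nabla_b$ map $\cO(A)$ to $\cO(A/\rho)$, and $\bar\nabla_b$ commutes with the shifts. So $\bar\cL-\p_\Om$ is slow. By \eqref{xieta} and \eqref{rules}, the difference $\nabla_b-\bar\nabla_b=\{\xi_b,\cdot\}$ maps $\cO(A)$ to $\cO(A\si/(\rho\om))$, and $\eta_b=\cO(\si)$. Hence
\begin{equation}\label{LL}
(\wt\cL-\bar\cL)f=\cO(A\si/\rho)\qquad\text{for }f=\cO(A).
\end{equation}
We have $D\ell=0$ and $\nabla_b\ell=Y_b$, so that
\[
\wt\cL\ell=-\sum_b\ga_b\eta_bY_b+f_0+\sum_b\ga_bT_b\{\xi_b,Y_b\}+\{\ell,\cR\},
\]
where
\[
f_0=\sum_b\ga_b\big(-\bar P_bY_b+T_b\bar\nabla_bY_b\big).
\]
The last two terms in $\wt\cL\ell$ are $\cO(\si^2/(\rho\om))$ and $\cO(\om^{2-M})$. By \eqref{sigma}, both are $\cO(\eps\si^2)$. The function $f_0=\cO(\rho\si)$ has zero average. Therefore Lemma~\ref{l:inv}.i provides $g=\cO(\eps\si)$ with $\bar\cL g=-f_0+\cO(\om^{-M})$, and by \eqref{LL} we have $(\wt\cL-\bar\cL)g=\cO(\eps\si^2)$. Using \eqref{Yb} and \eqref{xieta}, we arrive at
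\[
\wt\cL(\ell+g)=-\sum_b\ga_b\si_b^2G_b^2+\cO(\eps\si^2),\qquad\nabla_b(\ell+g)=\si_bG_b+\cO(\eps\si).
\]
It remains to set $J_\Om=(\ell+g)\circ\Phi^{-1}$. Relation \eqref{J1} follows from \eqref{Phi}. Relations \eqref{J2} and \eqref{J3} follow from the last display, since $G_b(Q)-G_b(q)=O(\eps)$.
\qed

\section{Chain of rotators with thermostats}\label{s:LF}

\subsection{Lyapunov function and energy decay rate}
From now on, unless stated otherwise, we impose the following condition.

\begin{asmp}\label{A}
Each $V_j$ is real-analytic, and $V_j'$ and $V_j''$ have no common zero.
\end{asmp}

Fix $\beta>0$ such that $\beta T_b<1$ for all $b\in\cB$, and put $\ga_b'=\ga_b(1-\beta T_b)>0$. Let $\cP_t$ be the Markov semigroup of \eqref{eq}. For an admissible $\Om$ we define
\begin{equation}\label{F}
\varphi_b=\int_0^1(1-t)\,\cP_t(G_b^2)\,dt,\qquad F_\Om=J_\Om-\sum_b\ga_b'\si_b^2\varphi_b,
\end{equation}
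and
\[
W_\Om=\exp\Big(\beta\Big(F_\Om-\frac{|\Om|^2}2+\frac{\rho^2}2\Big)\Big).
\]
Let $\zeta:\R\to[0,1]$ be a smooth function equal to $1$ on $(-\infty,2]$ and to $0$ on $[5/2,\infty)$, and let $\zeta_\Om(p)=\zeta(|p-\Om|/\rho)$. Our Lyapunov function is
\begin{equation}\label{W}
W=e^{\beta H}+\sum_{\Om\ \mathrm{admissible}}\zeta_\Om W_\Om.
\end{equation}

\begin{thm}\label{t:main}
Let Assumption~\ref{A} hold, $T_b\ge0$, $\beta T_b<1$ and $0<\de\le\de_0$. If $\om_*$ is large enough, then $W$ is smooth and satisfies
\begin{equation}\label{Wbounds}
e^{\beta H}\le W\le e^{\beta H+CH^{1-\de}}
\end{equation}
and
\begin{equation}\label{LW}
\cL W\le-c\,H^{1-2d}\,W+C.
\end{equation}
\end{thm}

The inequality of \cite{DLS} for the stochastic chain follows at once.

\begin{cor}\label{c:poly}
Under Assumption~\ref{A}, for any temperatures $T_b\ge0$ there is a smooth function $\wt W$ satisfying \eqref{DLS}.
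\end{cor}

\begin{proof}
The function $f(s)=(2d+\log s)^{2d+1}$ is increasing and concave on $[1,\infty)$. By \eqref{Wbounds}, $f(W)$ is comparable to $H^{2d+1}$ and $f'(W)$ is comparable to $H^{2d}/W$. By concavity and \eqref{LW},
\[
\cL f(W)\le f'(W)\,\cL W\le-cH+C.
\]
We take $\wt W=f(W)/c$.
\end{proof}

\subsection{Three lemmas}
The first lemma is standard. We use H\"ormander's theorem in the following form \cite{Ho,IK}. Consider a non-explosive diffusion with smooth coefficients. If the noise fields and their iterated brackets with each other and with the drift span the tangent space at every point, then the transition probabilities have densities that are smooth in $(t,x,y)$ for $t>0$.

\begin{lem}\label{l:hor}
If $T_1>0$, the transition probabilities of \eqref{eq} have such densities.
\end{lem}

\begin{proof}
Let $\Xi$ be the drift, and let $\mathfrak M$ be the module over $C^\infty(\cM)$ generated by $\p_{p_1}$ and its iterated brackets with $\Xi$ and $\p_{p_1}$. It is closed under brackets with $\Xi$ and with its own elements. Suppose that $\p_{p_i}\in\mathfrak M$ for $i\le j$. The field $[\p_{p_j},\Xi]$ equals $\p_{q_j}$ up to a multiple of $\p_{p_j}$, so $\p_{q_j}\in\mathfrak M$. If $j<N$, then $[\p_{q_j},\Xi]=V_j''(r_j)\p_{p_{j+1}}$ modulo the fields $\p_{p_i}$, $i\le j$. Further brackets with $\p_{q_j}$ give $V_j^{(m)}(r_j)\p_{p_{j+1}}\in\mathfrak M$ for all $m\ge2$. As $V_j''$ is analytic and not identically zero, finitely many of these derivatives have no common zero. So $\p_{p_{j+1}}\in\mathfrak M$, and induction completes the proof.
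\end{proof}

The dissipation in \eqref{J3} vanishes on the zero set of $G_b$. The next lemma shows that solutions do not stay near this set, whatever the velocities of the other rotators are.

\begin{lem}\label{l:obs}
Let $1\le a\le N-1$, $a+1\notin\cB$, and let $G_1$ be given by \eqref{G}. There are $c,R>0$ such that
\[
\int_0^1\cP_t(G_1^2)(p,q)\,dt\ge c\qquad\text{whenever }|p_a-p_{a+1}|\ge R.
\]
\end{lem}

\begin{proof}
Suppose the contrary. Then there are solutions $(p^n,q^n)(t)$ with deterministic initial data, driven by the same Brownian motions, such that $|p_a^n(0)-p_{a+1}^n(0)|\to\infty$ and $G_1(q^n(t))\to0$ in the measure $\mathfrak m=dt\otimes\mathbb P$, $t\in[0,1]$. Write $G_1=\prod_{j\le a}f_j(r_j)$, where $f_a=\Psi_a$ and $f_j=V_j''$ for $j<a$. Each $f_j$ is analytic and not identically zero, so it has finitely many zeros. We shall prove that along a subsequence
\begin{equation}\label{small}
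\lim_{s\to0}\,\limsup_{n\to\infty}\,\mathfrak m\{|f_j(r_j^n)|\le s\}=0,\qquad1\le j\le a.
\end{equation}
Then for some $s>0$ and all large $n$ we have $|G_1(q^n)|\ge s^a$ on a set of measure at least $1/2$, which is a contradiction.

The interaction forces are bounded, and among the sites $1,\dots,a+1$ only the first has a thermostat. Hence for $t\in[0,1]$
\begin{align*}
\dot r_1^n&=e^{-\ga_1t}p_1^n(0)-p_2^n(0)+O(1),\\
\dot r_j^n&=p_j^n(0)-p_{j+1}^n(0)+O(1),\qquad2\le j\le a,
\end{align*}
where the remainders are bounded by an a.s.\ finite random constant independent of $n$. Put $\lambda_1^n=|p_1^n(0)|+|p_2^n(0)|$, and $\lambda_j^n=|p_j^n(0)-p_{j+1}^n(0)|$ for $2\le j\le a$. After passing to a subsequence, each bond $j\le a$ is either \emph{fast}, meaning $\lambda_j^n\to\infty$, or \emph{bounded}, meaning $\sup_n\lambda_j^n<\infty$. The bond $a$ is fast. All subsequences below are non-random.

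\smallskip
{\it Fast bonds.} Along a subsequence, $\dot r_j^n/\lambda_j^n$ converges a.s., uniformly on $[0,1]$, to a function $u(t)=u_0+u_1e^{-\ga_1t}$ with $|u_0|+|u_1|=1$. Let $f\in C(\T)$ have zero mean, let $\hat f$ be its periodic primitive, and let $\psi\in C^1[0,1]$. Integration by parts shows that
\[
\int_0^1f(r_j^n)\,u\psi\,dt=\frac1{\lambda_j^n}\int_0^1\psi\,\frac d{dt}\hat f(r_j^n)\,dt+o(1)\to0.
\]
Since $u$ has at most one zero, the functions $u\psi$ are dense in $L^1(0,1)$. Therefore, a.s., for every $f\in C(\T)$
\begin{equation}\label{equi}
\int_0^tf(r_j^n(t'))\,dt'\to\frac t{2\pi}\int_\T f.
\end{equation}
The convergence is uniform in $t\in[0,1]$, because the left-hand sides are uniformly Lipschitz. Applying \eqref{equi} to continuous majorants of the indicator of $\{|f_j|\le s\}$, we get \eqref{small}.

\smallskip
{\it Bounded bonds.} Let the bond $j$ be bounded. Consider the maximal block of sites $i_0,\dots,i_1$ that contains $j,j+1$ and is connected by bounded bonds; then $i_1\le a$. If $i_0=1$, the initial momenta in the block are bounded. If $i_0>1$, they are bounded in the frame moving with the velocity $p^n_{i_0}(0)$, and passing to this frame does not change the equations of the block. So we may assume that the initial data of the block converge.

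The bonds that join the block to the rest of the chain are fast. By \eqref{equi} with $f=V_i'$, the time integrals of the forces they exert tend to zero uniformly. By Gronwall's inequality, the motion of the block converges a.s., uniformly on $[0,1]$, to a solution of the equations of the isolated block, which carries a thermostat only if $i_0=1$. To get \eqref{small}, it now suffices to check that the limit satisfies $V_j''(r_j(t))\ne0$ for $\mathfrak m$-almost all points.

If $i_0=1$ and $T_1>0$, this follows from Lemma~\ref{l:hor} applied to the block. Otherwise the limit solves an analytic ordinary differential equation along which the energy does not increase. So it extends to an analytic solution on $[0,\infty)$ with bounded momenta. If $V_j''(r_j(t))$ vanished on a set of positive measure, it would vanish identically, and $r_j$ would be constant. By Assumption~\ref{A}, the quantity
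\[
\frac d{dt}(p_{j+1}+\dots+p_{i_1})=V_j'(r_j)
\]
would then be a non-zero constant. This contradicts the boundedness of the momenta.
\end{proof}

The last lemma says that the balls around admissible vectors cover the region in which the thermostats do not dissipate energy directly.

\begin{lem}\label{l:cover}
Fix $C_0$ and $\om_*$. If $\sum_bp_b^2\le C_0$ and $|p|$ is large enough, then there is an admissible $\Om$ with $|p-\Om|\le\rho/2$ and $\rho^2\ge|p|$.
\end{lem}

\begin{proof}
Let $p'$ be obtained from $p$ by replacing the components $p_b$, $b\in\cB$, by zeros. Put $L=\max_j|p_j'|$, which is comparable to $|p|$, and $m=\lceil L^{2\de}\rceil\ge2$. By Dirichlet's theorem there are an integer $1\le n\le m^N$ and $v\in\Z^N$ such that
\[
|np_j'/L-v_j|\le1/m\qquad\text{for all }j.
\]
Then $v_b=0$ for $b\in\cB$, and $\max_j|v_j|=n$. Put $\om=\lfloor L/n\rfloor$. Since $n\le CL^{2N\de}$ and $2N\de\le1/10$, we have $cL^{9/10}\le\om\le L$. Hence $n\le C\om^{20N\de/9}=o(\om^\kappa)$, and $\Om=\om v$ is admissible for large $|p|$. Finally,
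\[
|p_j'-\om v_j|\le\frac L{nm}+n\le2\om^{1-2\de}+n=o(\rho),
\]
while $|p-p'|\le\sqrt{C_0}$ and $\rho\ge cL^{9(1-\de)/10}\ge|p|^{1/2}$.
\end{proof}

\subsection{Proof of the theorem}
We repeatedly use the identity
\begin{equation}\label{exp}
\cL e^{\beta f}=\beta e^{\beta f}\Big(\cL f+\beta\sum_b\ga_bT_b(\p_{p_b}f)^2\Big).
\end{equation}

\smallskip
\noindent{\it Step 1: the local inequality.}
The noise in \eqref{eq} is additive, and all derivatives of the drift of order at least one are bounded. So on $0\le t\le1$ each derivative of the solution with respect to the initial data is bounded by a non-random constant. Consequently $\varphi_b$ is smooth and is bounded together with each of its derivatives. The backward Kolmogorov equation and integration by parts in $t$ give
\[
\cL\varphi_b=\bar G_b-G_b^2,\qquad\bar G_b:=\int_0^1\cP_t(G_b^2)\,dt.
\]
Since $\si\le1/\om\le\eps$, Proposition~\ref{p:J} implies that on $\cD_3$
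\begin{align*}
\p_{p_b}F_\Om&=\si_bG_b+O(\eps\si),\\
\cL F_\Om&=-\sum_b\si_b^2\big(\beta\ga_bT_bG_b^2+\ga_b'\bar G_b\big)+O(\eps\si^2).
\end{align*}
In \eqref{exp} the terms containing $G_b^2$ cancel, and we get
\[
\cL W_\Om=\beta W_\Om\Big(-\sum_b\ga_b'\si_b^2\bar G_b+O(\eps\si^2)\Big).
\]
On $\cD_3$ we have $|p_a-p_{a+1}|\ge\om-6\rho$. For large $\om_*$, Lemma~\ref{l:obs} therefore gives $\bar G_1\ge c$, and its mirror image gives $\bar G_N\ge c$ if $N\in\cB$. We fix $\om_*$ so large that the error term is absorbed and that $|\Om|/2\le|p|\le2|\Om|$ on $\cD_3$. Then, by \eqref{sigma},
\begin{equation}\label{local}
\cL W_\Om\le-c\si^2W_\Om\le-cH^{1-2d}W_\Om\qquad\text{on }\cD_3.
\end{equation}

\smallskip
\noindent{\it Step 2: the size of the summands.}
We have $F_\Om=\Om\cdot p+O(1)$ and $\Om\cdot p-|\Om|^2/2=H-|p-\Om|^2/2+O(1)$. Thus on $\cD_3$
\begin{equation}\label{size}
W_\Om=e^{\beta H}\exp\Big(\frac\beta2\big(\rho^2-|p-\Om|^2\big)+O(1)\Big).
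\end{equation}
If $\zeta_\Om(p)\ne0$, then $\om\le|\Om|\le2|p|$. So the sum in \eqref{W} is locally finite and has at most $CH^{(N+1)/2}$ non-zero terms at each point, and in each of them $\rho^2\le CH^{1-\de}$. This proves the smoothness of $W$ and \eqref{Wbounds}.

\smallskip
\noindent{\it Step 3: the cut-offs.}
We have
\[
\cL(\zeta_\Om W_\Om)=\zeta_\Om\cL W_\Om+W_\Om\Big(\cL\zeta_\Om+2\beta\sum_b\ga_bT_b\,\p_{p_b}\zeta_\Om\,\p_{p_b}F_\Om\Big).
\]
The expression in parentheses is $O(1)$, because the forces are bounded and $|p_b|\le3\rho$ on $\cD_3$. It vanishes unless $|p-\Om|\ge2\rho$, and in that case $W_\Om\le Ce^{\beta H}e^{-3\beta\rho^2/2}$ by \eqref{size}. The series
\[
\sum_\Om e^{-3\beta\rho^2/2}\le C\sum_{\om\ge1}\om^{N\kappa}e^{-3\beta\om^{2-2\de}/2}
\]
converges. So the total contribution of the cut-offs is at most $Ce^{\beta H}$. Next, \eqref{exp} with $f=H$ gives
\[
\cL e^{\beta H}=\beta e^{\beta H}\sum_b(\ga_bT_b-\ga_b'p_b^2).
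\]
Denoting $\Sigma=\sum_\Om\zeta_\Om W_\Om$ and using \eqref{local}, we obtain
\begin{equation}\label{almost}
\cL W\le-c_1H^{1-2d}\,\Sigma+\Big(C_1-c_1\sum_bp_b^2\Big)e^{\beta H}
\end{equation}
with some $c_1,C_1>0$.

\smallskip
\noindent{\it Step 4: conclusion.}
If $c_1\sum_bp_b^2\ge C_1+1$, the last term in \eqref{almost} is at most $-e^{\beta H}$. Since $H^{1-2d}\le1$, it follows that $\cL W\le-cH^{1-2d}W$.

In the opposite case, and for large $H$, take the vector $\Om$ from Lemma~\ref{l:cover}. For it $\zeta_\Om=1$, and by \eqref{size}
\[
\Sigma\ge W_\Om\ge c\,e^{\beta H}e^{3\beta|p|/8}.
\]
Hence $(C_1+1)e^{\beta H}\le\frac12c_1H^{1-2d}\Sigma$ once $H$ is large enough, and \eqref{almost} again gives $\cL W\le-cH^{1-2d}W$. The remaining points form a bounded set, on which $W$ and $\cL W$ are bounded. This proves \eqref{LW}.
\qed

\section{Optimality of the energy decay rate}\label{s:opt}

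Let $k$ be a site at distance $d$ from $\cB$, and let $e_k$ be the $k$-th basis vector. For $L\in\N$ we consider the solution of \eqref{eq} starting from $x_L=(Le_k,0)$. The value of a function $f$ on this solution at time $t$ is denoted by $f_t$.

\begin{thm}\label{t:opt}
Let $0<\theta<1$.

i) Let all $T_b=0$, and let the $V_j$ be arbitrary $C^\infty$ functions. Then for large $L$
\[
H_t\ge H_0-C-C\,t\,H_0^{-(2d-1)}\qquad\text{for }0\le t\le H_0^{2d-\theta}.
\]

ii) Under Assumption~\ref{A}, for any temperatures $T_b\ge0$,
\[
\mathbb P\big(|p(t)-Le_k|\le L/2\ \text{ for all }0\le t\le H_0^{2d-\theta}\big)\to1\qquad\text{as }L\to\infty.
\]
\end{thm}

For $\cB=\{1\}$, it is shown in \cite[Corollary 3.2]{DLS} that $H_t\le H_0-ctH_0^{-(2N-3)}$ when $H_0^{2N-7/2}\ll t\ll H_0^{2N-2}$. Item i) gives the reverse inequality, up to the constant, for $H_0^{2N-3}\le t\le H_0^{2N-2-\theta}$. So that bound is sharp for all smooth potentials to which it applies.

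Item ii) shows that the growth exponent in \eqref{DLS} is optimal at every temperature. Indeed, if $\wt W\ge0$ is smooth and $\cL\wt W\le-H+C$, then $\wt W(x_L)\ge\E\int_0^t(H_s-C)\,ds$. With $t=H_0^{2d-\theta}$ this gives $\wt W(x_L)\ge cH_0^{2d+1-\theta}$ for large $L$.

\begin{proof}[Proof of Theorem \ref{t:opt}]
We apply Proposition~\ref{p:J} with $\de=\frac12\min(\theta,\de_0)$, $\om=L$ and $v=e_k$, and write $J=J_\Om$. Here $\rho=L^{1-\de}$ and $\si=L^{1-2d}$. Put $t_*=L^{4d-4\de}$, so that $\si^2t_*=L^{2-4\de}$, and $t_*\ge H_0^{2d-\theta}$ for large $L$. Let $\tau$ be the minimum of $t_*$ and the first time at which $|p(t)-\Om|=\rho$. By \eqref{J1}, and since $p(0)=\Om$,
\begin{equation}\label{conf}
\tfrac12|p(t)-\Om|^2=(H_t-H_0)-(J_t-J_0)+O(1),\qquad t\le\tau.
\end{equation}
By It\^o's formula, \eqref{J2} and \eqref{J3},
\[
J_t-J_0=O(\si^2t)+\mathsf M_t,\qquad t\le\tau,
\]
where $\mathsf M$ is a martingale with $\E\,\mathsf M_\tau^2\le C\si^2t_*$.

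In case i) we have $\mathsf M=0$ and $H_t\le H_0$. The right-hand side of \eqref{conf} is thus at most $CL^{2-4\de}<\rho^2/2$, so $\tau=t_*$. Since the left-hand side is non-negative, $H_t\ge H_0-C-C\si^2t$, as claimed.

In case ii), Doob's inequality shows that $\sup_{t\le\tau}|\mathsf M_t|\le L^{2-4\de}$ with probability tending to $1$. Let $W$ be the function from Theorem~\ref{t:main}, constructed with $2\de$ in place of $\de$. Since $\cL W\le C$, the process $W_t+C(t_*-t)$ is a non-negative supermartingale on $[0,t_*]$. So, with probability at least $1-1/L$,
\[
\sup_{t\le t_*}W_t\le L(W_0+Ct_*).
\]
By \eqref{Wbounds}, this implies $H_t\le H_0+CL^{2-4\de}$ for $t\le t_*$. On the intersection of the two events the right-hand side of \eqref{conf} is again less than $\rho^2/2$, and $\tau=t_*$. It remains to note that $\rho\le L/2$ for large $L$.
\end{proof}

\section{Mixing in chains of arbitrary length}\label{s:mix}

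For a signed measure $\mu$ and a positive function $f$ on $\cM$ we put $\|\mu\|_f=\sup_{|g|\le f}\int g\,d\mu$. For $f=1$ this is the total variation norm.

\begin{thm}\label{t:mix}
Let Assumption~\ref{A} hold and $T_b>0$ for all $b\in\cB$. Then equation \eqref{eq} has a unique stationary probability measure $\mu$. For any $0\le\beta_1<1/\max_bT_b$ and $\beta_2>\beta_1$ there are $c,C>0$ such that
\begin{equation}\label{mix}
\|\cP_t(x,\cdot)-\mu\|_{e^{\beta_1H}}\le C\,e^{\beta_2H(x)}\exp\big(-c\,t^{1/(2d)}\big)
\end{equation}
for all $x\in\cM$ and $t\ge0$. This estimate is false if $1/(2d)$ is replaced by a larger number, whatever the values of $\beta_1,\beta_2,c,C$ are.
\end{thm}

A set $\cK$ is called \emph{petite} if some average in $t$ of the measures $\cP_t(x,\cdot)$ is bounded from below by a non-zero measure independent of $x\in\cK$. The chain $(\cP_n)_{n\in\N}$ is \emph{irreducible} if there is a non-zero measure such that every set of positive measure is reached with positive probability from every point. We use the following result of Douc, Fort and Guillin \cite{DFG}, in the form given in \cite[Theorem 2.1]{CEP}.

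\begin{prop}\label{p:DFG}
Suppose that the chain $(\cP_n)$ is irreducible. Let $W\ge1$ be a smooth function tending to infinity with $|p|$ and satisfying $\cL W\le-\psi(W)+C\mathbf 1_\cK$, where $\cK$ is a compact petite set and $\psi:[1,\infty)\to(0,\infty)$ is increasing, concave and differentiable. Then there is a unique stationary probability measure $\mu$, and for every $z\in[0,1]$
\[
\|\cP_t(x,\cdot)-\mu\|_{\psi(W)^z}\le C_z\,W(x)\,\psi\big(\Theta^{-1}(t)\big)^{z-1},\qquad\Theta(u)=\int_1^u\frac{ds}{\psi(s)}.
\]
\end{prop}

The proof of the next lemma follows an argument of Hairer \cite{Ha}.

\begin{lem}\label{l:irr}
Under the assumptions of Theorem~\ref{t:mix}, the chain $(\cP_n)$ is irreducible and every compact set is petite.
\end{lem}

\begin{proof}
Let $\cP'_t$ correspond to the equation obtained from \eqref{eq} by replacing the friction terms $-\ga_bp_b$ by $-\ga_bT_bp_b$, the noise being unchanged. Its thermostats have temperature $1$, so the Gibbs probability measure $\mu'=\mathrm{const}\cdot e^{-H}dp\,dq$ is stationary for it. By Girsanov's theorem, the measures $\cP_t(x,\cdot)$ and $\cP_t'(x,\cdot)$ are equivalent. By Lemma~\ref{l:hor} and Scheff\'e's lemma, for $t>0$ both semigroups map bounded measurable functions to continuous ones.

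Let $U$ be a non-empty open set and let
\[
E=\{x:\cP_n'(x,U)=0\text{ for all }n\ge1\}.
\]
The continuous function $u=\cP_1'\mathbf 1_E$ equals $1$ on $E$ and has the same $\mu'$-integral as $\mathbf 1_E$. So $u=\mathbf 1_E$ almost everywhere. Then $u$ takes only the values $0$ and $1$, and it is constant because $\cM$ is connected. If $E$ were non-empty, we would get $\mu'(E)=1$ and $\mu'(U)=\int\cP_1'(x,U)\,d\mu'=0$, which is false. Therefore the continuous function
\[
w(x)=\sum_{n\ge1}2^{-n}\cP_n(x,U)
\]
is positive everywhere.

The density of $\cP_1$ is continuous and positive somewhere. So we can choose $U$ and a non-zero measure $\mu_0$ such that $\cP_1(x,\cdot)\ge\mu_0$ for $x\in U$. Then $\sum_{n\ge1}2^{-n}\cP_{n+1}(x,\cdot)\ge w(x)\mu_0$ for all $x$, which gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mix}]
Choose $\beta$ with $\beta_1<\beta<\min(\beta_2,1/\max_bT_b)$, and let $W$ be the corresponding function from Theorem~\ref{t:main}. The function
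\[
\psi(s)=c_0\,s\,(2d+\log s)^{1-2d}
\]
is increasing and concave on $[1,\infty)$ and tends to infinity. Since $\beta H\le\log W$, for small $c_0>0$ inequality \eqref{LW} gives $\cL W\le-2\psi(W)+C$. Hence $\cL W\le-\psi(W)+C\mathbf 1_\cK$ with a compact set $\cK$, and by Lemma~\ref{l:irr} Proposition~\ref{p:DFG} applies. Here
\[
\Theta(u)=\frac{(2d+\log u)^{2d}-(2d)^{2d}}{2d\,c_0},\qquad\text{so that}\qquad\psi\big(\Theta^{-1}(t)\big)\ge c\exp\big(c\,t^{1/(2d)}\big).
\]
Take $z\in(\beta_1/\beta,1)$. By \eqref{Wbounds}, $e^{\beta_1H}\le C\psi(W)^z$ and $W\le Ce^{\beta_2H}$. This proves \eqref{mix}.

Suppose now that \eqref{mix} holds with an exponent $\alpha>1/(2d)$. Choose $\theta\in(0,1)$ with $\alpha(2d-\theta)>1$, and take $x=x_L$, $t=H(x_L)^{2d-\theta}$. As $L\to\infty$, the right-hand side tends to zero. On the other hand, the set $\{|p|\ge L/2\}$ has $\mu$-measure tending to $0$, while by Theorem~\ref{t:opt}.ii its $\cP_t(x_L,\cdot)$-measure tends to $1$. This is a contradiction.
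\end{proof}

Assumption~\ref{A} entered only through Lemmas~\ref{l:hor} and~\ref{l:obs}. We do not know whether Theorem~\ref{t:main} holds for all smooth non-degenerate potentials. We have also not treated pinned rotators or the strongly pinned oscillators of \cite{HM}, and we have not tracked the dependence of the constants on $N$.

\end{document}
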